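\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eu}{\mathrm{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The Upper Matching Conjecture for All but\\ Finitely Many Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for all sufficiently large $r$, and for every $q$ and $m$, the disjoint union of $q$ copies of $K_{r,r}$ has the largest number of $m$-matchings among the $r$-regular graphs on $2qr$ vertices. It is the only extremal graph when $4\le m\le qr$. Together with a theorem of Davies, Jenssen and Perkins on graphs of fixed degree, this proves the Upper Matching Conjecture of Friedland, Krop and Markstr\"om for all but finitely many graphs. For $m\le 1+qr/12$ we prove the conjecture with no exceptions.
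\\[\baselineskip]
2020 Mathematics Subject Classification: 05A16, 05C31, 05C35, 05C70, 82B20
\\[\baselineskip]
Keywords and phrases: Upper Matching Conjecture, regular graphs, matching polynomial, monomer-dimer model, stability.
\end{abstract}

\section{Introduction}

All graphs in this paper are finite and simple. An \emph{$m$-matching} of a graph $F$ is a set of $m$ pairwise disjoint edges. We write $\phi(m,F)$ for the number of $m$-matchings, and put $\Phi_F(x)=\sum_m\phi(m,F)x^m$.

Throughout, $r\ge2$ and $q\ge 1$ are integers, $n=qr$, and $G$ is an $r$-regular graph on $2n$ vertices, not necessarily bipartite. We let $H=qK_{r,r}$ be the disjoint union of $q$ copies of $K_{r,r}$, and write $G\ne H$ if the two graphs are not isomorphic. The \emph{Upper Matching Conjecture} (UMC) of Friedland, Krop and Markstr\"om \cite{FKM} is the inequality
\begin{equation}\label{umc}
\phi(m,G)\le\phi(m,H),\qquad m=1,\ldots,n.
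\end{equation}
It is stated in \cite{FKM} first for bipartite graphs and then in general. It is proved there for $r=2$, and for bipartite $G$ when $m\le4$. The case $m=n$ follows from Bregman's inequality \cite{Bre} and its extension by Kahn and Lov\'asz, see \cite{AF}. The companion conjecture on lower bounds was settled by Csikv\'ari \cite{Csi}.

Approximate versions of (\ref{umc}) were obtained in \cite{CGT,IK}. Davies, Jenssen, Perkins and Roberts \cite{DJPR1} proved that
\begin{equation}\label{defD}
D(x):=\log\frac{\Phi_H(x)}{\Phi_G(x)}
\end{equation}
is nondecreasing for $x\geq 0$, and deduced (\ref{umc}) up to a factor $O(\sqrt n)$. In \cite{DJPR2} they proved (\ref{umc}) for $m\ge\varepsilon n$ and $n\ge N(r,\varepsilon)$. The strongest result we know of is due to Davies, Jenssen and Perkins.

\begin{theo}[{\cite[Theorem 1]{DJP}}]\label{djp}
For each $r\ge2$ there is $N(r)$ such that (\ref{umc}) holds whenever $n\ge N(r)$, with strict inequality if $G\ne H$ and $4\le m\le n$.
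\end{theo}

Since the threshold depends on $r$, infinitely many cases remain. In particular the theorem does not cover dense graphs, where $q$ is fixed and $r$ grows. Our aim is to remove this dependence.

\begin{theo}\label{main}
There is an absolute constant $r_0$ such that (\ref{umc}) holds for all $r\ge r_0$ and all $q\ge1$, with strict inequality if $G\ne H$ and $4\le m\le n$.
\end{theo}

Applying Theorem \ref{djp} to the degrees below $r_0$, we obtain:

\begin{corol}\label{finite}
There is an absolute constant $n_0$ such that the conclusion of Theorem \ref{main} holds for every degree $r$ whenever $n\ge n_0$. Thus at most finitely many graphs violate the UMC.
\end{corol}

We also prove (\ref{umc}) for all $r$ and $q$ when $m\le1+n/12$. The corresponding range in \cite{DJP} is $m\le\varepsilon(r)n$. We do not prove the UMC in full. It remains open for finitely many graphs, and the value of $r_0$ given by our proof is far too large for these to be checked by computer.

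The paper is organized as follows. In \S2 we derive a recurrence for certain factorial moments and use it to treat $m\le1+n/12$. The recurrence is a coefficientwise version of the constraints in the linear program of \cite{DJPR1}. In \S3 we bound $D$ from below, uniformly in $r$, by a spectral quantity $\Delta$ which vanishes only for $H$. In \S4 we show that $D$ is very small for a counterexample. The idea of combining stability with a local limit argument is taken from \cite{DJPR2}. The additional point here is that monotonicity and analyticity bound the derivatives of $D$ in terms of $D$ itself. In \S5 we show that a graph with small $\Delta$ differs from $H$ in few edges. In \S6 we count the almost perfect matchings of such graphs. In \S7 we prove Theorem \ref{main}.

We use the following notation. We write $(c)_i=c(c-1)\cdots(c-i+1)$. The constants in $O(\cdot)$ and $\gtrsim$ are positive and absolute unless stated otherwise. For $x>0$, the \emph{$x$-random matching} of $F$ takes the value $M$ with probability $x^{\#M}/\Phi_F(x)$. It leaves a vertex set $U$ uncovered with probability $\Phi_{F-U}(x)/\Phi_F(x)$, and conditionally on this event it is the $x$-random matching of $F-U$.

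\section{A recurrence for small matchings}

Let $M$ be a matching of $G$. For an uncovered vertex $v$, let $c_v$ be the number of its covered neighbors. An edge $vw$ is \emph{free} if both its ends are uncovered. In that case let $\tau_{vw}$ be the number of uncovered common neighbors of $v$ and $w$. Put $\sigma_0(vw)=0$ and
\[
\sigma_i(vw)=(c_v-c_w)\big((c_v)_i-(c_w)_i\big)+i\,\tau_{vw}\big((c_v)_{i-1}+(c_w)_{i-1}\big),\qquad i\ge1.
\]
Thus $\sigma_1=(c_v-c_w)^2+2\tau_{vw}$. Since $(c+1)_i-(c)_i=i(c)_{i-1}$, we have
\begin{equation}\label{sigma}
0\le i\,\big(\min(c_v,c_w)\big)_{i-1}\,\sigma_1\le\sigma_i\le i\,r^{i-1}\sigma_1 .
\end{equation}
Define
\[
Y_i(k)=\sum_{\#M=k}\ \sum_{v\text{ uncovered}}(c_v)_i,\qquad
S_i(k)=\sum_{\#M=k}\ \sum_{vw\text{ free}}\sigma_i(vw).
\]
Note that $Y_{r+1}=0$, and that $Y_i(0)=0$ for $i\ge1$.

\begin{lemma}\label{rec}
For $k\ge 0$ and $0\le i\le r-1$,
\begin{gather}
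Y_0(k)=2(n-k)\phi(k,G),\qquad rY_0(k)-Y_1(k)=2(k+1)\phi(k+1,G),\label{rec0}\\
Y_{i+1}(k+1)=(r-i)(r-i-1)Y_i(k)-2(r-i-1)Y_{i+1}(k)+Y_{i+2}(k)+S_i(k).\label{reci}
\end{gather}
If $G=H$ then all $S_i(k)$ vanish. If $G\ne H$ then $S_1(0)+S_1(1)\ge1$.
\end{lemma}

\begin{proof}
The first identity is clear. The second holds because $\sum_v(r-c_v)$ is twice the number of free edges.

The number $Y_{i+1}(k+1)$ counts triples $(M',v,w)$ with weight $(c_v-1)_i$, where $M'$ is a $(k+1)$-matching, $v$ is uncovered, and $w$ is a covered neighbor of $v$. Delete the edge $ww'$ of $M'$ at $w$. We get a $k$-matching $M$, an oriented free edge $(v,w)$, and one of the $r-c_w-1$ uncovered neighbors $w'\ne v$ of $w$. This correspondence is a bijection. In terms of $M$, the weight is $(c_v+1)_i$ if $w'$ is adjacent to $v$, and $(c_v)_i$ otherwise. Write $r-c_w-1=(r-c_v-1)+(c_v-c_w)$ and sum over both orientations of each free edge. This gives
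\[
Y_{i+1}(k+1)=\sum_{\#M=k}\ \sum_{v\text{ uncovered}}(r-c_v)(r-c_v-1)(c_v)_i+S_i(k).
\]
Now (\ref{reci}) follows from
\[
(r-c)(r-c-1)(c)_i=(r-i)(r-i-1)(c)_i-2(r-i-1)(c)_{i+1}+(c)_{i+2}.
\]

In $H$ every free edge has $c_v=c_w$ and $\tau_{vw}=0$. If $G$ has a triangle then $S_1(0)>0$. Suppose that $G\ne H$ has no triangle. Then it has a path $w,v,y,z$ with $wz$ not an edge, since otherwise every component would be complete bipartite. For $M=\{yz\}$ we get $c_v=1$ and $c_w=0$, so $S_1(1)>0$.
\end{proof}

\begin{theo}\label{small}
If $1\le m\le1+n/12$ then $\phi(m,G)\le\phi(m,H)$. The inequality is strict if $m\ge4$ and $G\ne H$.
\end{theo}

\begin{proof}
Let $Z_i(k)$ be $r^{-i}$ times the difference between $Y_i(k)$ for $G$ and $Y_i(k)$ for $H$. Put $\epsilon_i=1-i/r$ and $\gamma_k=(n-k-1)/(k+1)$. By Lemma \ref{rec},
\begin{align*}
r^{-1}Z_0(k+1)&=\gamma_k\big(Z_0(k)-Z_1(k)\big),\\
r^{-1}Z_{i+1}(k+1)&=\epsilon_i\epsilon_{i+1}Z_i(k)-2\epsilon_{i+1}Z_{i+1}(k)+Z_{i+2}(k)+r^{-i-2}S_i(k).
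\end{align*}
For a real vector $\beta=(\beta_0,\ldots,\beta_r)$ put $\beta_{r+1}=0$ and
\[
L_\beta(k)=\beta_0Z_0(k)-\sum_{i=1}^r\beta_iZ_i(k),\qquad \|\beta\|=\sum_{i\ge3}2^{i-2}|\beta_i|.
\]
By (\ref{sigma}) and the inequality $i\le2^{i-1}$,
\begin{equation}\label{step}
r^{-1}L_\beta(k+1)=L_{\beta'}(k)-\sum_{i=1}^{r-1}r^{-i-2}\beta_{i+1}S_i(k)
\le L_{\beta'}(k)-r^{-3}(\beta_2-\|\beta\|)S_1(k),
\end{equation}
where
\begin{gather*}
\beta_0'=\gamma_k\beta_0-\epsilon_1\beta_1,\qquad
\beta_1'=\gamma_k\beta_0-2\epsilon_1\beta_1+\epsilon_1\epsilon_2\beta_2,\\
\beta_i'=\beta_{i-1}-2\epsilon_i\beta_i+\epsilon_i\epsilon_{i+1}\beta_{i+1},\qquad 2\le i\le r.
\end{gather*}

Call $\beta$ \emph{admissible} if $\beta_0\ge\beta_1\ge9\beta_2$, $\beta_1>0$ and $\beta_2\ge\|\beta\|$. We claim that if $\beta$ is admissible and $\gamma_k\ge11$, then $\beta'$ is admissible and $\beta_2'>\|\beta'\|$. Indeed, $\beta_0'-\beta_1'=\epsilon_1(\beta_1-\epsilon_2\beta_2)\ge0$ and $\beta_1'\ge9\beta_1$. Also $\beta_2'\le\beta_1$, because $|\beta_3|\le\beta_2/2$. Finally,
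\[
\beta_2'\ge\beta_1-2\beta_2-|\beta_3|,\qquad
\|\beta'\|\le2\beta_2+\tfrac92\|\beta\|-|\beta_3|,
\]
so $\beta_2'-\|\beta'\|\ge\beta_1-\frac{17}2\beta_2>0$. This proves the claim.

The vector $\beta=(1,1,0,\ldots,0)$ is admissible, and by (\ref{rec0}),
\[
L_\beta(m-1)=\frac{2m}r\big(\phi(m,G)-\phi(m,H)\big).
\]
Our assumption on $m$ gives $\gamma_k\ge11$ for $k\le m-2$. Apply (\ref{step}) for $k=m-2,\ldots,0$, and note that all $Z_i(0)$ vanish. We find that $\phi(m,H)-\phi(m,G)$ is at least a nonnegative combination of the numbers $S_1(k)$, in which the coefficients with $k\le m-3$ are positive. The last statement of Lemma \ref{rec} now gives the strict inequality.
\end{proof}

\section{Lower bounds for the ratio of matching polynomials}

\subsection{An identity}

Put $f_l=\Phi_{K_{l,l}}$, $g_l=\Phi_{K_{l,l-1}}$ and $g_0=1$. Let $\widehat S_i(x)=\sum_kS_i(k)x^k$, and define $\widehat Y_i(x)$ in the same way.

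\begin{lemma}\label{ident}
We have
\begin{equation}\label{Dprime}
xD'(x)=\frac12\sum_{i=1}^{r-1}x^{i+2}\,\frac{g_{r-1-i}(x)}{f_r(x)}\,\frac{\widehat S_i(x)}{\Phi_G(x)} .
\end{equation}
In particular $D$ is nonnegative and nondecreasing on $[0,\infty)$. If $G\ne H$ then $D(\frac1{nr})\ge n^{-8}/60$.
\end{lemma}

\begin{proof}
Expanding at a vertex gives $f_l=g_l+lxf_{l-1}$ and $g_{l+1}=f_l+lxg_l$. Hence
\[
g_{l+1}=(1+2lx)g_l-l(l-1)x^2g_{l-1}.
\]
The recurrence (\ref{reci}) reads
\[
\big(1+2(r-i-1)x\big)\widehat Y_{i+1}-(r-i)(r-i-1)x\widehat Y_i-x\widehat Y_{i+2}=x\widehat S_i .
\]
Multiply by $x^ig_{r-1-i}$ and sum over $0\le i\le r-1$. The terms with $\widehat Y_2,\ldots,\widehat Y_r$ cancel, leaving
\[
g_r\widehat Y_1-r(r-1)xg_{r-1}\widehat Y_0=\sum_{i=1}^{r-1}x^{i+1}g_{r-1-i}\widehat S_i .
\]
By (\ref{rec0}), $\widehat Y_0=2(n\Phi_G-x\Phi_G')$ and $\widehat Y_1=r\widehat Y_0-2\Phi_G'$. So the left-hand side equals $2(nrf_{r-1}\Phi_G-f_r\Phi_G')$. As $f_r'=r^2f_{r-1}$ and $\Phi_H=f_r^q$, this is $2f_r\Phi_GD'$, which proves (\ref{Dprime}).

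Let $G\ne H$ and $0\le x\le\frac1{nr}$. Then $f_r(x)\le\eu$, $\Phi_G(x)\le\eu$ and $\widehat S_1(x)\ge x$. Hence $D'(x)\ge x^3/(2\eu^2)$, and integration gives the last claim.
\end{proof}

The monotonicity of $D$ is the theorem of \cite{DJPR1} quoted in the Introduction. We need the exact formula (\ref{Dprime}) for the estimates below.

\subsection{A spectral bound}

Let $A$ be the adjacency matrix of $G$ and let $T=A/r$. Sums over $\mu$ run over the eigenvalues of $T$, with multiplicity. For $0<u\le\frac14$ define
\[
\Delta=\tr T^3+\sum_\mu\mu^2(1-\mu^2),\qquad
\Delta_u=\tr T^3+\sum_\mu\frac{\mu^2(1-\mu^2)}{1+\mu+u}.
\]

\begin{lemma}\label{spec}
We have $\Delta_u\ge\Delta/3$ and $\Delta_u\gtrsim\min(1,\Delta/u)$. If $G\ne H$ then $\Delta\ge r^{-4}$.
\end{lemma}

\begin{proof}
The first inequality is clear. Next, $r^4\Delta=r\tr A^3+(r^2\tr A^2-\tr A^4)$, and the expression in parentheses counts the walks of length $3$ with nonadjacent ends. So $r^4\Delta$ is a positive integer if $G\ne H$.

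For the second inequality we may assume that $\Delta$ is below a small absolute constant. Then every eigenvalue has $|\mu|\le0.1$ or $|\mu|\ge0.9$. Let $n_+$ be the number of eigenvalues in $[0.9,1]$, and let $\delta_+$ be the sum of $1-|\mu|$ over them. Define $n_-$ and $\delta_-$ in the same way for $[-1,-0.9]$. Let $\delta_0$ be the sum of $\mu^2$ over the remaining eigenvalues. Then $\delta_++\delta_-+\delta_0=O(\Delta)$.

From $\tr T^2=2q$ and $0\le\tr T^3\le\Delta$ we get $n_++n_-=2q+O(\Delta)$ and $n_+-n_-=O(\Delta)$. As these are integers, $n_+=n_-=q$. The same two traces now give
\[
\delta_0\le2\delta_++2\delta_-,\qquad \tr T^3+2\delta_+\le3\delta_-+\delta_0/10 .
\]
It follows that $\Delta\le\tr T^3+2\delta_++2\delta_-+\delta_0=O(\delta_-)$. The eigenvalues near $-1$ alone give $\Delta_u\gtrsim\delta_-/(\delta_-+u)$, and the lemma follows.
\end{proof}

In the next two lemmas $r$ is sufficiently large and
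\begin{equation}\label{ux}
r^{-1/10}\le u\le\tfrac14,\qquad x=\frac{1-u}{ru^2}.
\end{equation}
The symbol $o(\cdot)$ refers to $r\to\infty$ and is uniform in all other parameters. The first lemma is a quantitative form of the fact, going back to Kahn and Kim \cite{KK}, that in a regular graph of large degree the probability that a vertex is uncovered hardly depends on the graph.

\begin{lemma}\label{monomer}
Let $F$ be an $r$-regular graph, $U$ a set of at most $\sqrt r$ vertices, and $v\notin U$. Then
\[
p(U,v):=\frac{\Phi_{F-U-v}(x)}{\Phi_{F-U}(x)}=u\,(1+o(u)).
\]
\end{lemma}

\begin{proof}
For every $U$ we have $1/p(U,v)=1+x\sum_wp(U\cup\{v\},w)$, where $w$ runs over the neighbors of $v$ outside $U$. In particular $u^2\le p(U,v)\le1$. Let $e_k$ be the maximum of $|\log(p(U,v)/u)|$ over $\#U\le k$ and $v\notin U$. Then $e_k\le\log(1/u)$. If $\#U\le k\le2\sqrt r$, then
\[
u/p(U,v)=u+(1-u)\eu^\theta\quad\text{with}\quad|\theta|\le e_{k+1}+2k/r\le1/u-1 .
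\]
For $\theta\le0$, the logarithm of $u+(1-u)\eu^\theta$ lies in $[(1-u)\theta,0]$ by concavity. For $\theta>0$ it is positive and at most
\[
\theta-u(1-\eu^{-\theta})\le\theta-\frac{u\theta}{1+\theta}\le(1-u^2)\theta .
\]
So $e_k\le(1-u^2)e_{k+1}+4r^{-1/2}$. Iterating from $k=\lfloor\sqrt r\rfloor$, we get
\[
e_k\le(1-u^2)^k\log(1/u)+4r^{-1/2}u^{-2}=O(r^{-3/10})=o(u).\qedhere
\]
\end{proof}

\begin{lemma}\label{gap}
Under (\ref{ux}) we have $xD'(x)\gtrsim\Delta_u$.
\end{lemma}

\begin{proof}
Fix an edge $vw$, and let $d=d_{vw}$ be the number of common neighbors of $v$ and $w$. Let $N$ be the vertex-edge incidence matrix of $G$, so that $NN^\top=r(I+T)$. Let $\one_v$ be the unit vector at $v$, and put
\[
a=A(\one_v-\one_w),\quad b=N^\top a,\quad b'=N^\top\big((1+u)I+T\big)^{-1}a,\quad Q=Q_{vw}=\langle b,b'\rangle .
\]
Expanding $a$ in the eigenvectors of $T$, we see that the Euclidean norms satisfy
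\begin{equation}\label{norms}
|b|^2\le3Q,\qquad|b'|^2\le Q/u,\qquad|Nb'|^2\le rQ .
\end{equation}
Let $M$ be the $x$-random matching of $G'=G-v-w$. We regard it as a matching of $G$ in which $vw$ is free. We first show that
\begin{equation}\label{local}
\E\,\sigma_1(vw)\gtrsim u\,(Q/r+d).
\end{equation}

Lemma \ref{monomer} gives $\E\,\tau_{vw}\gtrsim ud$, which suffices if $d\ge uQ/100$. So let $d<uQ/100$. We must show that $X=c_v-c_w=\sum_{e\in M}b_e$ satisfies $\E X^2\gtrsim uQ/r$. We use an argument of Cram\'er--Rao type. In this argument $e$ and $e'$ denote edges of $G'$. Put
\[
\Psi=\sum_eb'_e\big(\one[e\in M]-x\one[e\text{ is free}]\big).
\]
Adding a free edge multiplies the probability of a matching by $x$. So for every function $h$,
\begin{equation}\label{parts}
\E[\Psi h]=x\sum_eb'_e\,\E\big[\one[e\text{ is free}]\,(h(M\cup\{e\})-h(M))\big].
\end{equation}
Among the edges of $G$ that meet $\{v,w\}$, the vector $b$ equals $\pm1$ on $2d$ edges and $0$ on the others. These edges contribute at most $\sqrt{2d}\,|b'|\le Q/7$ to $\langle b,b'\rangle$. Taking $h=X$ and using Lemma \ref{monomer} and (\ref{norms}), we get
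\[
\E[\Psi X]=x\sum_eb_eb'_e\,\Prob(e\text{ is free})\ge xu^2\big(\tfrac67Q-o(u)|b||b'|\big)\ge\frac Q{2r}.
\]
Taking $h=\Psi$ in (\ref{parts}) gives
\[
\E\Psi^2=(x+x^2)\sum_e(b'_e)^2\,\Prob(e\text{ is free})
+x^2\sum_{\#(e\cap e')=1}b'_eb'_{e'}\,\Prob(e,e'\text{ are free}).
\]
Since $x\le1$, the first term is $O(|b'|^2/r)$. In the second term each probability is $u^3(1+o(u))$. Moreover,
\[
\sum_{\#(e\cap e')=1}b'_eb'_{e'}\le\sum_{y\ne v,w}\Big(\sum_{e\ni y}b'_e\Big)^2\le3|Nb'|^2+3|b'|^2,\qquad
\sum_{\#(e\cap e')=1}|b'_eb'_{e'}|\le2r|b'|^2 .
\]
By (\ref{norms}) the second term is therefore at most $O(x^2u^3rQ)$, and so $\E\Psi^2=O(Q/(ru))$. The Cauchy--Schwarz inequality gives $\E X^2\ge(\E[\Psi X])^2/\E\Psi^2\gtrsim uQ/r$. This proves (\ref{local}).

We next pass from $\sigma_1$ to $\sigma_i$. Let $k=\lfloor\sqrt r\rfloor-2$. The number of uncovered neighbors of $v$ in $G'$ is $r-1-c_v$, and Lemma \ref{monomer} gives $\E(r-1-c_v)_k\le(1.1ur)^k$. By Markov's inequality, $c_v<(1-2u)r$ has probability at most $(1.1/1.9)^k$. The same holds for $w$. Now $\sigma_1\le3r^2$. Also, since $b$ is an integer vector, (\ref{norms}) shows that $Q/r+d$ is either $0$ or at least $1/(3r)$. Hence (\ref{local}) remains true when the expectation is restricted to the event $c_v,c_w\ge(1-2u)r$. On this event (\ref{sigma}) gives $\sigma_i\gtrsim ir^{i-1}\sigma_1$ for $1\le i\le1/u$.

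The edge $vw$ is free in the $x$-random matching of $G$ with probability $(1+o(1))u^2$. Thus, for $1\le i\le1/u$,
\[
\frac{\widehat S_i(x)}{\Phi_G(x)}\gtrsim ir^{i-1}u^3\sum_{vw}(Q_{vw}/r+d_{vw}).
\]
We have $\sum_{vw}d_{vw}=\frac12r^3\tr T^3$ and $\sum_{vw}aa^\top=A(rI-A)A$. The latter gives
\[
\sum_{vw}Q_{vw}=r^4\sum_\mu\frac{\mu^2(1-\mu^2)}{1+\mu+u}.
\]
Therefore $\widehat S_i(x)/\Phi_G(x)\gtrsim ir^{i+2}u^3\Delta_u$. Lemma \ref{monomer} for $F=K_{r,r}$ gives $g_{r-1-i}/f_r\gtrsim u^{2i+3}$ for these $i$. So the $i$-th term of (\ref{Dprime}) is $\gtrsim i(1-u)^{i+2}u^2\Delta_u\gtrsim iu^2\Delta_u$. Summing over $i\le1/u$ completes the proof.
\end{proof}

\begin{theo}\label{stab}
For sufficiently large $r$ and all $x\ge r^{-4/5}$,
\[
D(x)\gtrsim\Delta\log r\qquad\text{and}\qquad D(x)\gtrsim\min(1,r^{1/10}\Delta).
\]
\end{theo}

\begin{proof}
In (\ref{ux}) we have $x\le r^{-4/5}$ and $-\frac{d}{du}\log x\ge2/u$. By Lemma \ref{gap},
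\[
D(r^{-4/5})\gtrsim\int_{r^{-1/10}}^{1/4}\Delta_u\,\frac{du}u .
\]
Use the first bound of Lemma \ref{spec} on the whole interval, and the second on $[r^{-1/10},2r^{-1/10}]$.
\end{proof}

\section{From the polynomial to its coefficients}

In this section $n/12\le m<n$ and $j=n-m$. Let $x_0>0$ be the point at which the $x_0$-random matching of $H$ has expected size $m$. For $F\in\{G,H\}$, let $\Var_F$ be the variance of the size of the $x_0$-random matching of $F$. Let
\[
P_F=\phi(m,F)x_0^m/\Phi_F(x_0)
\]
be the probability that this size equals $m$.

By the theorem of Heilmann and Lieb \cite{HL}, $\Phi_F(x)=\prod_{i=1}^n(1+\lambda_ix)$ with all $\lambda_i\ge0$. So the size is a sum of $n$ independent Bernoulli variables. We also use Darroch's theorem \cite{Dar}: if such a sum has an integer mean, then the mean is a most likely value.

\begin{lemma}\label{var}
We have $rx_0\ge m/j$, $\ j/14\le\Var_H\le j$, and $P_H\gtrsim j^{-1/2}$.
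\end{lemma}

\begin{proof}
Write $x=x_0$. Let $t$ be the number of uncovered vertices on one side of $K_{r,r}$ under the $x$-random matching. Its mean is $\bar t=j/q\le11r/12$, and $x(s+1)^2\Prob(t=s+1)=(r-s)\Prob(t=s)$. So $\Psi=xt^2-(r-t)$ satisfies
\[
\E[\Psi h(t)]=\E\big[(r-t)(h(t+1)-h(t))\big]
\]
for every function $h$. Taking $h=1$ gives $x=(r-\bar t)/\E t^2$. Since $\max(\bar t,\bar t^2)\le\E t^2\le r\bar t$, we get $rx\ge(r-\bar t)/\bar t=m/j$ and $x(2\bar t+1)\le3(r-\bar t)/\bar t$.

Taking $h=t$ gives $\E[\Psi(t-\bar t)]=r-\bar t$. Taking $h=\Psi$ and using Jensen's inequality gives $\E\Psi^2\le(r-\bar t)(1+x(2\bar t+1))$. By the Cauchy--Schwarz inequality,
\[
\frac1{\Var t}\le\frac1{r-\bar t}+\frac3{\bar t}\le\frac{14}{\bar t}.
\]
Hence $\Var_H=q\Var t\ge j/14$. The bound $\Var_H\le j$ holds because $n-\#M$ is a sum of independent Bernoulli variables with mean $j$. The bound on $P_H$ now follows from Chebyshev's inequality and Darroch's theorem.
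\end{proof}

\begin{theo}\label{transfer}
For every positive integer $k$ there is a constant $C_k$, depending only on $k$, such that $\phi(m,G)\ge\phi(m,H)$ implies $D(x_0)\le C_kj^{-k}$.
\end{theo}

\begin{proof}
Implied constants in this proof may depend on $k$. Put $\eta=D(x_0)$. The hypothesis says that
\begin{equation}\label{hyp}
P_G\ge\eu^\eta P_H .
\end{equation}
By Lemma \ref{var}, $\eta=O(\log(2j))$. This proves the theorem for bounded $j$. So it suffices to reach a contradiction when $j$ is large and $\eta>j^{-k}$.

The function $\psi(s)=D(x_0\eu^s)$ is analytic for $|\mathrm{Im}\,s|<\pi$. Its derivative is $J_G(s)-J_H(s)$, where $J_F(s)=\sum_{i=1}^n(1+\lambda_ix_0\eu^s)^{-1}$. We have $J_H(0)=j$ and
\[
\eta\ge\psi(0)-\psi(-1)=\int_{-1}^0(J_G-J_H)\,ds\ge J_G(0)-\eu j,
\]
so $J_G(0)=O(j)$. For $|s|\le1$ the real part of $\eu^s$ exceeds $1/6$, and hence $|J_F(s)|\le6J_F(0)$. It follows that $\psi=O(j)$ on the unit disc.

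Let $\rho=j^{-1/4}$, and let $p$ be the Taylor polynomial of $\psi$ at $0$ of degree $4k+3$. For $|s|\le\rho$,
\[
\psi(s)-p(s)=O(j\rho^{4k+4})=O(\eta).
\]
By monotonicity, $0\le\psi\le\eta$ on $[-\rho,0]$, so $p=O(\eta)$ on this interval. All norms on the polynomials of degree at most $4k+3$ are equivalent. After rescaling by $\rho$, this shows that $p$, and hence $\psi$, is $O(\eta)$ on the disc $|s|\le\rho$. Cauchy's estimates give
\begin{equation}\label{cauchy}
\psi''(0)=O(\eta j^{1/2}),\qquad\psi(s)-\eta=O(\eta j^{-1/12})\quad\text{for }|s|\le j^{-1/3}.
\end{equation}
In particular $\Var_G=\Var_H-\psi''(0)\ge j/15$.

Let $\chi_F(\theta)=\Phi_F(x_0\eu^{i\theta})/\Phi_F(x_0)$. This is the characteristic function of a sum of independent Bernoulli variables. So for $|\theta|\le\pi$,
\[
|\chi_F(\theta)|\le\exp\big(-\Var_F\,(1-\cos\theta)\big)\le\exp(-j\theta^2/75).
\]
Also $\chi_G(\theta)=\chi_H(\theta)\eu^{\eta-\psi(i\theta)}$. Apply Fourier inversion, using (\ref{cauchy}) for $|\theta|\le j^{-1/3}$:
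\[
P_G-P_H\le\frac1{2\pi}\int_{-\pi}^\pi|\chi_G-\chi_H|\,d\theta
=O\big(\eta j^{-1/12}j^{-1/2}+\exp(-j^{1/3}/75)\big).
\]
Since $\eta>j^{-k}$ and $P_H\gtrsim j^{-1/2}$, the right-hand side is less than $\eta P_H$ for large $j$. This contradicts (\ref{hyp}).
\end{proof}

\section{Graphs with small $\Delta$}

\begin{theo}\label{structure}
If $\Delta$ is below a suitable absolute constant, then there is a copy of $H$ on the vertex set of $G$ which contains all but $O(\Delta r^2)$ edges of $G$.
\end{theo}

\begin{proof}
Let $\rho(v,w)=1-(A^2)_{vw}/r$. This is the size of the symmetric difference of the neighborhoods of $v$ and $w$, divided by $2r$. So $\rho$ satisfies the triangle inequality. Put $F(v)=\sum_w\rho(v,w)(1-\rho(v,w))$. Then
\[
\sum_vF(v)=r^2(\tr T^2-\tr T^4)\le\Delta r^2 .
\]
Let $U_\alpha(v)=\{w:\rho(v,w)\le\alpha\}$. Since $\sum_w(1-\rho(v,w))=r$, we have
\begin{equation}\label{ball}
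|\#U_\alpha(v)-r|\le F(v)/\alpha,\qquad0<\alpha\le\tfrac12 .
\end{equation}

Call $v$ \emph{typical} if $F(v)\le r/100$. At most $100\Delta r$ vertices are atypical. Two typical vertices $v,v'$ cannot have $\frac1{10}<\rho(v,v')\le\frac15$. Otherwise the set $U_{1/20}(v')$, which has at least $0.8r$ elements, would consist of vertices $w$ with $\frac1{20}\le\rho(v,w)\le\frac14$, forcing $F(v)>r/100$. Therefore $\rho\le\frac1{10}$ is an equivalence relation on the typical vertices, and distinct classes are at distance more than $\frac15$.

Let $C_1,\ldots,C_p$ be the classes, and let $v_i$ minimize $F$ on $C_i$. The sets $U_{1/10}(v_i)$ are pairwise disjoint, and $C_i$ is the set of typical vertices in $U_{1/10}(v_i)$. By (\ref{ball}), $\#C_i\ge r/2$, and so $\sum_iF(v_i)\le2\Delta r$. Using (\ref{ball}) again, we get $\sum_i|\#C_i-r|\le120\Delta r$. Hence $|2qr-pr|\le220\Delta r$, and $p=2q$. So there is a partition of the vertices into sets $V_1,\ldots,V_{2q}$ of size $r$ with $\sum_i\#(V_i\setminus C_i)=O(\Delta r)$.

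Let $B$ be the matrix in which each row indexed by $V_i$ equals row $v_i$ of $A$. The number of entries in which $B$ differs from $A$ is
\[
2r\sum_i\sum_{v\in V_i}\rho(v,v_i)\le2r\Big(\tfrac{10}9\sum_iF(v_i)+O(\Delta r)\Big)=O(\Delta r^2).
\]
As $A$ is symmetric, $B$ and $B^\top$ also differ in $O(\Delta r^2)$ entries. On a block $V_i\times V_k$, the matrix $B$ has equal rows and $B^\top$ has equal columns. If their densities of ones on this block are $\alpha$ and $\alpha'$, then they differ there in
\[
r^2\big(\alpha(1-\alpha')+\alpha'(1-\alpha)\big)\ge r^2\min(\alpha,1-\alpha)
\]
entries. Consequently $B$, and so also $A$, is within $O(\Delta r^2)$ entries of a $(0,1)$ matrix that is constant on blocks.

Let $A^*$ be obtained from $A$ by taking the majority value on each block, with ties broken to $0$. Then $A^*$ is symmetric and differs from $A$ in $O(\Delta r^2)<r^2/10$ entries. Each row of blocks of $A$ contains exactly $r^2$ ones, so each row of blocks of $A^*$ contains exactly one block of ones. This block is not on the diagonal, since otherwise $\tr A^3\ge0.7r^3>\Delta r^3$. Thus $A^*$ is the adjacency matrix of a copy of $H$.
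\end{proof}

\section{Almost perfect matchings}

In this section $H$ is placed on the vertex set of $G$, and its $i$-th component has sides $V_i^+$ and $V_i^-$. An edge of $G$ is \emph{good} if it belongs to $H$, and \emph{bad} otherwise. Let $b$ be the number of bad edges. For a matching $M$ of $G$, let $\kappa(M)$ be the number of bad edges in $M$.

\begin{lemma}\label{fewbad}
Let $n/12\le m<n$ and $j=n-m$, and suppose that $\phi(m,G)\ge\phi(m,H)$. Then the average of $\kappa(M)$ over the $m$-matchings of $G$ is $O(\sqrt j\,b/r)$.
\end{lemma}

\begin{proof}
Let $x=x_0$ and $t$ be as in Lemma \ref{var}. Choose $a$ vertices on one side of $K_{r,r}$ and $a'$ on the other. They are all uncovered with probability $\E[(t)_a(t)_{a'}]/((r)_a(r)_{a'})$. Counting matchings with $a$ ordered marked edges gives $x^a\,\E[(t)_a^2]=\E(r-t)_a\le(r)_a$. By the Cauchy--Schwarz inequality and $(r)_a\ge(r/\eu)^a$, the probability above is at most $(\eu/(rx))^{(a+a')/2}$. Multiplying over the components, we get
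\[
x^\kappa\Phi_{H-U}(x)\le(\eu/r)^\kappa\Phi_H(x)\qquad\text{whenever }\#U=2\kappa .
\]
Put $\lambda=\eu b/r$. By choosing the bad edges first, we see that the number of $m$-matchings of $G$ with $\kappa$ bad edges is at most
\[
\frac{\lambda^\kappa}{\kappa!}\,\Phi_H(x)x^{-m}=\frac{\lambda^\kappa}{\kappa!}\,\frac{\phi(m,H)}{P_H}.
\]
The matchings with $\kappa\le12\lambda$ contribute at most $12\lambda$ to the average. For $\kappa>12\lambda$ we have $\kappa\lambda^\kappa/\kappa!\le12\lambda(\eu/12)^\kappa$. So the other matchings contribute $O(\lambda/P_H)=O(\sqrt j\,\lambda)$.
\end{proof}

\begin{theo}\label{top}
Let $y$ be larger than a suitable absolute constant, and let $j\ge1$ be an integer with $j^{10}\le y\le\sqrt r$. Then
\[
\sum_{\#M=n-j}\Big(1-2^{-y/3}-\frac{3y\,\kappa(M)}r\Big)\le\eu^{-D(r/y^2)}\,\phi(n-j,H),
\]
where the sum is over the $(n-j)$-matchings of $G$.
\end{theo}

\begin{proof}
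Put $x=r/y^2$. If a matching of $G$ leaves $t_i^\pm$ vertices of $V_i^\pm$ uncovered, put
\[
\nu_i=t_i^+-t_i^-,\qquad a_i=|\nu_i|,\qquad s_i=\min(t_i^+,t_i^-).
\]
We call $\nu$ the \emph{imbalance} of the matching and $(\nu,s)$ its \emph{type}. Its size is $n-\sum_i(s_i+a_i/2)$. Let $\Omega_\nu$ be the sum of $x^{\#M}/\Phi_H(x)$ over all matchings $M$ of $G$ with imbalance $\nu$. Then $\sum_\nu\Omega_\nu=\eu^{-D(x)}$. So it suffices to prove, for each $\nu$, that the matchings with imbalance $\nu$ contribute at most $\Omega_\nu\phi(n-j,H)$ to the sum in the theorem. We may assume that $\sum_ia_i$ is even and at most $2j$.

For integers $0\le a\le2j$ and $0\le k\le r-a$ define
\[
w_a(k)=\frac{r^{a/2}(r-a)_k}{k!\,(k+a)!},\qquad R_a=\sum_kw_a(k)x^{-k-a/2},\qquad
w(\nu,s)=(r!)^q\prod_iw_{a_i}(s_i).
\]
Then $w(0,s)$ is the number of matchings of $H$ of type $(0,s)$, and $\Phi_H(x)=(r!)^qx^nR_0^q$. Let $\xi_a$ be a random variable with $\Prob(\xi_a=k)$ proportional to $w_a(k)x^{-k}$. We have
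\[
\frac{\Prob(\xi_a=k+1)}{\Prob(\xi_a=k)}=\frac{y^2(r-a-k)}{r(k+1)(k+1+a)} .
\]
Summing over $k$ gives $\E[\xi_a(\xi_a+a)]\le y^2$. Also, the ratio is at least $2$ when $k+1\le y/2$. Hence
\begin{equation}\label{xi}
\E\,\xi_a\le y,\qquad\Prob(\xi_a=k)\le2^{j-y/2}\quad\text{for }k<j .
\end{equation}

\emph{Step 1: deleting good edges.}
Fix a type $(\nu,s)$ of size $n-j$, and put $r_i=r-s_i-a_i\ge r-2j$. Let $M$ have this type. Suppose that in the $i$-th component it has $h_i$ good edges and covers $\kappa_i$ vertices by bad edges. Then $r_i-\kappa_i\le h_i\le r_i$ and $\sum_i\kappa_i=2\kappa(M)$.

Let $s'=s+l$ with $0\le l_i\le r_i$. Deleting $l_i$ good edges in the $i$-th component, for each $i$, turns $M$ into a matching of type $(\nu,s')$. This can be done in $\prod_i\binom{h_i}{l_i}$ ways. The deleted edges belong to $H$, so each matching of type $(\nu,s')$ arises at most $\prod_i\binom{s_i'}{l_i}\binom{s_i'+a_i}{l_i}l_i!$ times. The number of matchings of type $(\nu,s')$ is therefore at least
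\[
\frac{w(\nu,s')}{w(\nu,s)}\sum_{M\text{ of type }(\nu,s)}\prod_i\frac{(h_i)_{l_i}}{(r_i)_{l_i}}
\ \ge\ \frac{w(\nu,s')}{w(\nu,s)}\sum_{M\text{ of type }(\nu,s)}\Big(1-\sum_i\frac{\kappa_is_i'}{r-2j}\Big).
\]
Here we used that $(h_i)_{l_i}/(r_i)_{l_i}$ is the probability that a random $l_i$-subset of an $r_i$-set avoids $r_i-h_i$ given points.

Multiply by $x^{n-\sum(s_i'+a_i/2)}/\Phi_H(x)$ and sum over $s'\ge s$. After normalization, this amounts to letting the $s_i'$ be independent and distributed as $\xi_{a_i}$. By (\ref{xi}) and $\sum_is_i\le j$, the event $s'\not\ge s$ has probability at most $j2^{j-y/2}\le2^{-y/3}$. Also $\E\sum_i\kappa_is_i'/(r-2j)\le3y\kappa(M)/r$. We obtain
\begin{equation}\label{del}
\sum_{M\text{ of type }(\nu,s)}\Big(1-2^{-y/3}-\frac{3y\,\kappa(M)}r\Big)\le\Omega_\nu\,w(\nu,s)\prod_i\frac{R_0}{R_{a_i}} .
\end{equation}
Let $W_\nu$ be the sum of $w(\nu,s)$ over all $s$ for which $(\nu,s)$ has size $n-j$. Then $W_0=\phi(n-j,H)$, so (\ref{del}) settles the case $\nu=0$. It remains to show that
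\begin{equation}\label{need}
W_\nu\le W_0\prod_i\frac{R_{a_i}}{R_0}\qquad\text{for }\nu\ne0 .
\end{equation}

\emph{Step 2: proof of (\ref{need}).}
For $a\ge1$ we have
\[
\frac{R_a}{R_0}=\E\Big[\frac{(r-\xi_0)_a}{(r)_a}\,\frac{y^a}{(\xi_0+a)_a}\Big]
\ge\E\Big[\max\Big(0,\frac y{\xi_0+a}-\frac yr\Big)^a\Big].
\]
The last function of $\xi_0$ is convex and nonincreasing. By Jensen's inequality and (\ref{xi}), $R_a/R_0\ge1-a(a/y+y/r)$. Since $y^2\le r$ and $\sum_ia_i\le2j$, it follows that
\begin{equation}\label{Rbound}
\prod_i\frac{R_{a_i}}{R_0}\ge1-\frac{6j^2}y .
\end{equation}

Let $I_a(z)=\sum_kz^{2k+a}/(k!\,(k+a)!)$, and write $[z^k]$ for the coefficient of $z^k$. The bounds $(r-a)_k\le r^k$ and $(r)_k\ge r^k(1-k^2/r)$ give
\[
W_\nu\le(r!)^qr^j\,[z^{2j}]\prod_iI_{a_i},\qquad
W_0\ge\Big(1-\frac{j^2}r\Big)(r!)^qr^j\,[z^{2j}]I_0^q .
\]
Each coefficient of $I_{a+2}$ is at most the corresponding coefficient of $I_a$. By direct calculation and Vandermonde's identity,
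\[
[z^{2k}]I_2=\frac k{k+1}[z^{2k}]I_0,\qquad[z^{2k}]I_1^2=\frac k{k+1}[z^{2k}]I_0^2 .
\]
The number of odd $a_i$ is even, so we may group the odd $a_i$ in pairs. As some $a_i$ is nonzero, we get $[z^{2j}]\prod_iI_{a_i}\le\frac j{j+1}[z^{2j}]I_0^q$. Finally, since $y$ is large and $y\ge j^{10}$,
\[
\frac j{j+1}\le\Big(1-\frac{j^2}r\Big)\Big(1-\frac{6j^2}y\Big).
\]
Together with (\ref{Rbound}), this proves (\ref{need}).
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $r$ be sufficiently large. Theorem \ref{small} covers all $m\le1+n/12$, and in particular $m\le3$. If $G\ne H$, then Lemma \ref{ident} gives
\[
\frac{\phi(n,G)}{\phi(n,H)}=\lim_{x\to\infty}\eu^{-D(x)}<1 .
\]
So it remains to derive a contradiction from the assumptions
\[
G\ne H,\qquad n/12<m<n,\qquad\phi(m,G)\ge\phi(m,H).
\]

Put $j=n-m$, and let $x_0$ be as in \S4. Theorem \ref{transfer} with $k=1000$ gives
\begin{equation}\label{tiny}
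D(x_0)=O(j^{-1000}).
\end{equation}
By Lemma \ref{var}, $x_0\ge m/(jr)\ge1/(nr)$, so Lemma \ref{ident} gives $D(x_0)\ge n^{-8}/60$. Comparing with (\ref{tiny}), we get $j=O(n^{1/125})$. Since $n\ge r$, this improves the bound on $x_0$ to
\[
x_0\ge\frac n{12jr}\ge r^{-4/5}.
\]
The first bound of Theorem \ref{stab} and (\ref{tiny}) now give $\Delta=O(j^{-1000}/\log r)$. On the other hand $\Delta\ge r^{-4}$ by Lemma \ref{spec}. Put $y=\Delta^{-1/100}$. Then
\[
y\gtrsim(\log r)^{1/100},\qquad j^{10}\le y\le r^{1/25}.
\]

In particular $\Delta$ is as small as we wish. By Theorem \ref{structure} we can place $H$ on the vertices of $G$ so that there are $b=O(\Delta r^2)$ bad edges. By Theorem \ref{top} and Lemma \ref{fewbad},
\[
\phi(m,G)\Big(1-2^{-y/3}-O\big(y\sqrt j\,\Delta\big)\Big)\le\eu^{-D(r/y^2)}\phi(m,H).
\]
Since $\phi(m,G)\ge\phi(m,H)$, $\Delta=y^{-100}$ and $\sqrt j\le y$, it follows that
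\[
1-\eu^{-D(r/y^2)}=O(y^{-98}).
\]
But $r/y^2\ge r^{-4/5}$ and $r^{1/10}\ge y^{5/2}$. So the second bound of Theorem \ref{stab} gives
\[
D(r/y^2)\gtrsim\min(1,r^{1/10}\Delta)\ge y^{-97.5}.
\]
The last two estimates are incompatible when $y$ is large, and hence when $r$ is large. This proves Theorem \ref{main}. \qed

\medskip

Corollary \ref{finite} follows with $n_0=\max_{2\le r<r_0}N(r)$. The cases of (\ref{umc}) that we leave open all satisfy
\[
3\le r<r_0,\qquad n<N(r),\qquad1+n/12<m<n .
\]

\end{document}
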